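# Real surfaces whose automorphisms are dense in the diffeomorphism group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moncet constructed real K3 surfaces of arbitrarily small concordance, and showed that positive concordance prevents the automorphism group from being dense in the diffeomorphism group of the real locus. We show that density does occur. For an open set of real K3 surfaces in $(\mathbf P^1)^3$, automorphisms are $C^\infty$-dense among area-preserving diffeomorphisms. For certain blow-ups of $\mathbf P^2$, they are dense among all diffeomorphisms of $\mathbf P^2(\mathbf R)$. Each of these surfaces has concordance zero, and the real entropies of its automorphisms are dense in $[0,\infty)$.

## 1. Introduction

Let $X$ be a smooth real projective surface with $X(\mathbf R)\ne\emptyset$. For $f\in\operatorname{Aut}(X_{\mathbf R})$, write $h_{\mathbf R}(f)$ and $h_{\mathbf C}(f)$ for its topological entropies on $X(\mathbf R)$ and $X(\mathbf C)$.

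The *concordance* $\alpha(X)\in[0,1]$ is the supremum of the exponents $\alpha$ for which there are $C>0$ and $q\ge1$ with the following property: every $q$-divisible real ample class contains a real curve $D$ with $\operatorname{length}D(\mathbf R)\ge C(\operatorname{area}D(\mathbf C))^\alpha$.

If $X$ is a K3 surface, its holomorphic 2-form defines an area measure $\mu$ on $X(\mathbf R)$, which every automorphism preserves.

### Previous results

Moncet [Mo] proved that
$$\alpha(X)\le h_{\mathbf R}(f)/h_{\mathbf C}(f)\qquad\text{whenever }h_{\mathbf C}(f)>0, \tag{1}$$
and deduced that K3 surfaces in $(\mathbf P^1)^3$ can have arbitrarily small concordance. He also proved that if $\alpha(X)>0$, then $\operatorname{Aut}(X_{\mathbf R})$ is not dense in $\operatorname{Diff}^\infty(X(\mathbf R))$. For K3 surfaces it is then discrete.

There have been two advances since.

* Filip and Tosatti [FT] found real K3 surfaces in $(\mathbf P^1)^3$ on which iterated commutators converge to the identity near the real locus. The automorphism group is then non-discrete, so $\alpha(X)=0$ by Moncet's theorem.
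* Cao [Ca] constructed a real K3 surface with an automorphism satisfying $h_{\mathbf C}>0=h_{\mathbf R}$. Its real locus consists of two tori, on which the automorphism is conjugate to Diophantine rotations. Again $\alpha(X)=0$.

Thus vanishing concordance, non-discreteness and zero real entropy are already available. To my knowledge, no surface with a dense automorphism group was known. The density theorem of Kollár and Mangolte [KM] concerns *birational* maps with non-real base points, rather than automorphisms of one projective surface.

### New results

Put $\Pi=(1+x_1^2)(1+x_2^2)(1+x_3^2)$. Let $\mathcal U$ be the set of real polynomials $P$ of degree at most 2 in each variable such that $1<P/\Pi<2$ on $\mathbf P^1(\mathbf R)^3$. It is bounded, open and nonempty.

**Theorem A.** *There is $t_0>0$ with the following property. Let $0<t<t_0$ and $P\in\mathcal U$, and suppose that the surface $X\subset(\mathbf P^1)^3$ defined by*
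$$(x_1+x_3)^2+(x_2+x_3)^2+x_3^2+t\,x_1x_2x_3+t^2P=1 \tag{2}$$
*is smooth. Then $X(\mathbf R)$ is a sphere, and $\operatorname{Aut}(X_{\mathbf R})$ is dense in $\operatorname{Diff}^\infty_\mu(X(\mathbf R))$.*

These surfaces form a nonempty open set of real K3 surfaces of tridegree $(2,2,2)$.

**Theorem B.** *There is a blow-up $X$ of $\mathbf P^2_{\mathbf R}$ at six pairs of conjugate non-real points such that $\operatorname{Aut}(X_{\mathbf R})$ is dense in $\operatorname{Diff}^\infty(X(\mathbf R))=\operatorname{Diff}^\infty(\mathbf P^2(\mathbf R))$. Two automorphisms, of orders 2 and 3, already generate a dense subgroup.*

In both theorems the closure is the largest possible. The consequences for entropy and concordance are as follows.

**Corollary C.** *Let $X$ be as in Theorem A or B.*

1. *Every diffeomorphism of $X(\mathbf R)$, assumed area-preserving in case A, is a $C^\infty$-limit of automorphisms $f_n$ with $h_{\mathbf C}(f_n)\to\infty$.*
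2. *For every $h\ge0$ there are automorphisms $f_n$ with $h_{\mathbf R}(f_n)\to h$ and $h_{\mathbf C}(f_n)\to\infty$. In particular, $\alpha(X)=\inf_{h_{\mathbf C}(f)>0} h_{\mathbf R}(f)/h_{\mathbf C}(f)=0$.*
3. *In case B, every structurally stable diffeomorphism of $\mathbf P^2(\mathbf R)$ is topologically conjugate to the real restrictions of automorphisms of arbitrarily large complex entropy. In particular, there are automorphisms of positive complex entropy whose real non-wandering set consists of three hyperbolic fixed points.*

### Method

The main tool is a density criterion for groups of analytic diffeomorphisms of the sphere (Theorem 1). The use of commutators near the identity comes from Ghys [Gh]. Loray and Rebelo [LR] produce vector fields in the closure of such groups by means of a contraction, which is unavailable when area is preserved. We instead prove an infinite-dimensional version of the Solovay–Kitaev correction scheme [DN]. For related density results for explicit transformations of spheres, see [DT].

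We apply the criterion to degenerations of the kind used in [Mo] and [FT]. The surfaces of Theorem B come from Lesieutre's tri-Coble construction [Le].

## 2. A density criterion

### 2.1. Statement

Let $S\subset\mathbf R^3$ be the unit sphere, with points $p=(x,y,z)$. A dot denotes the standard bilinear form on $\mathbf C^3$. Put
$$T_r=\{p\in\mathbf C^3:p\cdot p=1,\ |\operatorname{Im}p|<\sinh r\},$$
and let $\|\cdot\|_r$ be the supremum norm on $T_r$. Analytic objects on $S$ are identified with their holomorphic extensions. Real and imaginary parts are taken on $S$ and then extended, which does not increase $\|\cdot\|_r$.

Let $\mathcal H_l$ be the space of real spherical harmonics of degree $l$. Write $\nabla$ for the spherical gradient, and put $\nabla^\perp h=p\times\nabla h$. Thus $\operatorname{div}\nabla h=\operatorname{curl}\nabla^\perp h=\Delta h$. For $l\ge1$, put $\mathcal A_l=\nabla^\perp\mathcal H_l$ and $\mathcal B_l=\nabla\mathcal H_l$.

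We treat two cases together.

* **Case I.** $G$ is the group of smooth diffeomorphisms of $S$ preserving orientation and area, and $\mathfrak g=\bigoplus_l\mathcal A_l$.
* **Case II.** $G$ is the group of smooth orientation-preserving diffeomorphisms commuting with $p\mapsto-p$, and $\mathfrak g=\bigoplus_{l\text{ odd}}\mathcal A_l\oplus\bigoplus_{l\text{ even}}\mathcal B_l$. Here $G\cong\operatorname{Diff}^\infty(\mathbf P^2(\mathbf R))$.

Both groups are connected, by [EE] and [Ms]. In each case $\mathfrak g$ consists of the polynomial vector fields in the Lie algebra of $G$. Its summands are pairwise non-isomorphic irreducible representations of $SO(3)$.

**Theorem 1.** *Let $\Gamma_j\subset G$ be a sequence of groups of real-analytic diffeomorphisms. Assume:*

1. *For every $R$ in some dense subgroup of $SO(3)$, there are $\gamma_j\in\Gamma_j$ with $\gamma_j^{\pm1}\to R^{\pm1}$ uniformly on $T_3$.*
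2. *There are $g_j\in\Gamma_j$, positive numbers $t_j\to0$ and a field $W\in\mathfrak g$ such that $g_j=\mathrm{id}+t_jW+o(t_j)$ uniformly on $T_3$.*
3. *In Case I, $W$ has a nonzero component in $\mathcal A_2$. In Case II, it has nonzero components in both $\mathcal B_2$ and $\mathcal A_3$.*

*Then $\Gamma_j$ is $C^\infty$-dense in $G$ for every sufficiently large $j$.*

In this section $C$ denotes constants independent of the groups considered.

### 2.2. Brackets and harmonics

Put $u=x+iy$, so that $\|u\|_r\le e^r$. Define complex vector fields
$$J=\nabla^\perp(iz),\qquad A_l=u^{l-1}\nabla^\perp u,\qquad
B_l=\begin{cases}\nabla^\perp(iu^lz)&\text{in Case I},\\-u^{l-1}\nabla u&\text{in Case II}.\end{cases}$$
In Case II we use $A_l$ only for odd $l$, and $B_l$ only for even $l$. We call $A_l$ and $B_l$ the *basic fields of index $l$*, and write $Y_l$ for either one. They belong to $\mathfrak g\otimes\mathbf C$, and $\|Y_l\|_r\le Cle^{lr}$ for $r\le2$.

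We have $J(u)=u$, $A_l(u)=0$ and $B_l(u)=u^{l+1}$. In Case I we also have $B_l(z)=-lu^lz$. Together with $[\nabla^\perp u,\nabla u]=0$, these give
$$[J,Y_l]=lY_l,\qquad [B_l,B_m]=(m-l)B_{l+m},\qquad
[B_l,A_m]=\begin{cases}(l+m)A_{l+m}&\text{(I)},\\(m-1)A_{l+m}&\text{(II)}.\end{cases} \tag{3}$$
Choosing $l$ and $m$ within distance 2 of $n/2$, we see that every basic field of index $n>12$ can be written
$$Y_n=c[Y_l,Y_m],\qquad |c|\le1,\quad l+m=n,\quad l,m\le 2n/3. \tag{4}$$

**Lemma 2.** *The Lie algebra $\mathfrak g$ is generated by $\mathcal A_2$ in Case I, and by $\mathcal B_2\oplus\mathcal A_3$ in Case II.*

*Proof.* The generated subalgebra is $SO(3)$-invariant, so it contains every summand onto which it projects nontrivially.

In Case I, write $\{h,k\}=(\nabla^\perp h)(k)$. Take $h=xy$ and $k=\{z,h\}=y^2-x^2$. Then $\int z\{h,k\}=\int k^2\ne0$, which gives $\mathcal A_1$. Brackets with $B_1\in\mathcal A_2\otimes\mathbf C$ now give every $A_l$.

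In Case II, $\mathcal B_2$ consists of the projective vector fields of symmetric traceless matrices, so its brackets give $\mathcal A_1$. The identity $\operatorname{div}[\nabla^\perp(iu^2z),\nabla u^2]=-12u^4$ gives $\mathcal B_4$. Brackets with $B_2$ give the remaining summands, by (3). ∎

**Lemma 3.** *Let $h$ be bounded and holomorphic on $T_r$. For $l\ge1$, its harmonic component of degree $l$ has the form*
$$h_l=\sum_{j=1}^{4l+3}c_j(u\circ R_j)^l,\qquad R_j\in SO(3),\qquad \sum_j|c_j|\le6l^2e^{-lr}\|h\|_r.$$

*Proof.* Use probability measures on $S$ and $SO(3)$. Let $\rho_\theta$ be the rotation of angle $\theta$ about the $z$-axis. It maps $S$ into $T_r$ when $|\operatorname{Im}\theta|<r$. The identity $\langle h\circ\rho_\theta,u^l\rangle=e^{il\theta}\langle h,u^l\rangle$ extends to this strip, so $|\langle h,u^l\rangle|\le e^{-lr}\|h\|_r$. The same bound holds with $u\circ R$ in place of $u$.

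Schur orthogonality gives
$$h_l=\frac{2l+1}{\langle u^l,u^l\rangle}\int_{SO(3)}\langle h,(u\circ R)^l\rangle\,(u\circ R)^l\,dR .$$
Here $\langle u^l,u^l\rangle=\int_0^1(1-z^2)^l\,dz\ge1/(l+1)$. Now apply Carathéodory's convexity theorem in real dimension $4l+2$. ∎

### 2.3. Approximating vector fields by group elements

Let $\Gamma\subset G$ be a group of real-analytic diffeomorphisms. For a real tangent field $V$ that is bounded and holomorphic on $T_r$, define
$$d_r(V)=\inf\{\|g-\mathrm{id}-V\|_r:\ g\in\Gamma\text{ extends holomorphically to }T_r\}.$$
This quantity is nondecreasing in $r$, is 1-Lipschitz in $V$, and is at most $\|V\|_r$.

**Lemma 4.** *Let $1\le r-\delta<r\le2$. For any finite family of fields $V_i$ and any signs,*
$$d_{r-\delta}\Big(\sum\pm V_i\Big)\le\sum d_r(V_i)+C\delta^{-1}\Big(\sum\|V_i\|_r\Big)^2. \tag{5}$$
*If $\|V_i\|_r\le s$ and $d_r(V_i)\le\eta$ for $i=1,2$, then*
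$$d_{r-\delta}([V_1,V_2])\le C\delta^{-2}(s\eta+s^3). \tag{6}$$

*Proof.* Extend maps and fields homogeneously, with degree one, to the open set
$$U_r=\{\zeta p:p\in T_r,\ |\zeta-1|<r/4\}\subset\mathbf C^3 .$$
This respects composition and changes norms by a bounded factor. The set $U_r$ contains a $\delta/C$-neighbourhood of $U_{r-\delta}$, so Cauchy's estimates apply.

For (5), put $s=\sum\|V_i\|_r$. In both statements we may assume that $s/\delta$ is smaller than a fixed constant, since otherwise $g=\mathrm{id}$ gives the bound. Choose nearly optimal elements $g_i=\mathrm{id}+v_i$ with $\|v_i\|_r\le2\|V_i\|_r$.

By the contraction principle, $g_i^{-1}$ extends to $U_{r-\delta/2}$, where it equals $\mathrm{id}-v_i+O(\|v_i\|_r^2/\delta)$. Under successive application of the $g_i^{\pm1}$, a point of $U_{r-\delta}$ moves a total distance $O(s)$. Hence
$$g_1^{\pm1}\cdots g_m^{\pm1}=\mathrm{id}+\sum\pm v_i+O(s^2/\delta)\quad\text{on }U_{r-\delta}, \tag{7}$$
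uniformly in $m$. This proves (5).

Taylor's formula gives $g_2g_1-g_1g_2=Dv_2\,v_1-Dv_1\,v_2+O(s^3/\delta^2)$. Precomposing with $(g_1g_2)^{-1}=\mathrm{id}+O(s)$ changes the right side by $O(s^3/\delta^2)$. Replacing $v_i$ by $V_i$ changes it by $O(s\eta/\delta)$. This proves (6). ∎

### 2.4. The correction step

Let $E$ be the sum of the summands $\mathcal A_l,\mathcal B_l$ of $\mathfrak g$ with $l\le13$. Its complexification contains $J$ and all basic fields of index at most 12. Consider the following property of $\Gamma$:
$$\mathcal P(r,\varepsilon):\qquad d_r(V)\le\varepsilon^{3/2}\quad\text{for all }V\in E\text{ with }\|V\|_2\le\varepsilon .$$

**Proposition 5.** *There is $\varepsilon_*>0$, independent of $\Gamma$, such that the following holds. If $0<\varepsilon<\varepsilon_*$, $L=\log(1/\varepsilon)$ and $1+1/L\le r\le2$, then*
$$\mathcal P(r,\varepsilon)\ \Longrightarrow\ \mathcal P(r-1/L,\ \varepsilon^{5/4}).$$

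*Proof.* The plan is to expand the error of an approximation in basic fields, and then to cancel it by commutators.

Put $\delta=1/(3L)$ and $N=\lceil L^3\rceil$. Write $a\lesssim b$ if $a\le L^Cb$ for an absolute constant $C$. All $o(1)$ terms refer to $\varepsilon\to0$ and are uniform in $\Gamma$ and $r$.

*Step 1: approximating the basic fields of index at most $N$.* Let $\mathcal Y_k$ consist of the fields $R^*J$ and $e^{-lr}R^*Y_l$, where $R\in SO(3)$ and $l\le\min(N,12(3/2)^k)$. All of them satisfy $\|Y\|_r\lesssim1$.

Fix an absolute constant $C_0\ge1$ with $\|Y\|_2\le C_0$ on $\mathcal Y_0$. Put $a=\varepsilon/C_0$ and $r_k=r-2kL^{-2}$. Let $K_k\ge1$ be the least number such that
$$d_{r_k}(\operatorname{Re}(cY))\le K_k\varepsilon^{3/2}\qquad(Y\in\mathcal Y_k,\ c\in\mathbf C,\ |c|\le a).$$
By hypothesis, $K_0=1$.

Let $Y,Y'\in\mathcal Y_k$ and $0<|c|\le\varepsilon$. Put $m=\lceil|c|/a^2\rceil$, so that $m\lesssim\varepsilon^{-1}$, and write $c/m=c_1c_2$ with $|c_i|\le a$. Then
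$$\operatorname{Re}(c[Y,Y'])=m\big([\operatorname{Re}c_1Y,\operatorname{Re}c_2Y']-[\operatorname{Im}c_1Y,\operatorname{Im}c_2Y']\big).$$
At radius $r_k-L^{-2}$, each bracket on the right has norm $\lesssim\varepsilon^2$. By (6), the value of $d$ on it is $\lesssim K_k\varepsilon^{5/2}$. Applying (5) to the $2m$ terms gives
$$d_{r_{k+1}}(\operatorname{Re}(c[Y,Y']))\lesssim mK_k\varepsilon^{5/2}+m^2\varepsilon^4
\lesssim K_k(|c|\varepsilon^{1/2}+\varepsilon^{5/2}). \tag{8}$$

The normalizing factor $e^{-lr}$ is multiplicative in the index. So (4) and (8) imply $K_{k+1}\le L^CK_k$. All indices up to $N$ are reached at some $k_*=O(\log L)$, and
$$K_{k_*}\le\exp(C(\log L)^2)=\varepsilon^{-o(1)},\qquad r_{k_*+1}\ge r-\delta .$$
Apply (8) once more, using $[J,Y_l]=lY_l$. For $Y=e^{-lr}R^*Y_l$ with $l\le N$, and for $|c|\le\varepsilon$, we obtain
$$d_{r-\delta}(\operatorname{Re}(cY))\le\varepsilon^{-o(1)}(|c|\varepsilon^{1/2}+\varepsilon^{5/2}). \tag{9}$$

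*Step 2: expanding the error.* Let $V\in E$ with $\|V\|_2\le\varepsilon$. Choose $g=\mathrm{id}+v\in\Gamma$ with $\|v-V\|_r\le2\varepsilon^{3/2}$. Since $g\cdot g=1$, we have $p\cdot v=-\frac12v\cdot v=O(\varepsilon^2)$. Consider the tangent field
$$Z=v-(p\cdot v)p-V .$$
It satisfies $\|Z\|_r\lesssim\varepsilon^{3/2}$, so its curl and divergence are $\lesssim\varepsilon^{3/2}$ on $T_{r-1/N}$.

In Case I the divergence is even $\lesssim\varepsilon^2$ there. Indeed, the homogeneous extension of $g$ preserves volume, so $\det(I+Dv)=1$ and $|\operatorname{tr}Dv|\lesssim\varepsilon^2$. Moreover $\operatorname{tr}Dv=\operatorname{div}Z+3\,p\cdot v$. In Case II, $\operatorname{curl}Z$ is odd and $\operatorname{div}Z$ is even.

Now apply Lemma 3, at radius $r-1/N$, to the Hodge expansion
$$Z=-\sum_{l\ge1}\frac{\nabla^\perp(\operatorname{curl}Z)_l+\nabla(\operatorname{div}Z)_l}{l(l+1)} .$$
On $T_{r-\delta}$, the terms with $l>N$ contribute
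$$\lesssim\varepsilon^{3/2}\sum_{l>N}l^3e^{-l(\delta-1/N)}\lesssim\varepsilon^2,$$
because $N\delta\ge L^2/3$. For $l\le N$ we have $e^{-l(r-1/N)}\le e\cdot e^{-lr}$. In Case I, the gradient terms with $l\le N$ therefore contribute $\lesssim\varepsilon^2$. All remaining terms are combinations of rotated basic fields. Since $Z$ is real, we get
$$\Big\|Z-\sum_i\operatorname{Re}(c_iY^{(i)})\Big\|_{r-\delta}\lesssim\varepsilon^2,
\qquad \sum_i|c_i|\lesssim\varepsilon^{3/2},$$
with $O(N^2)$ fields $Y^{(i)}$ to which (9) applies.

*Step 3: cancelling the error.* By (5) and (9), $d_{r-2\delta}(Z)\le\varepsilon^{2-o(1)}$. Choose $h\in\Gamma$ with $\|h-\mathrm{id}-Z\|_{r-2\delta}\le\varepsilon^{2-o(1)}$. By (7),
$$\|gh^{-1}-\mathrm{id}-V\|_{r-3\delta}\le\varepsilon^{2-o(1)}.$$
For small $\varepsilon$ this is at most $\varepsilon^{15/8}=(\varepsilon^{5/4})^{3/2}$. ∎

### 2.5. Proof of Theorem 1

For any sequence of groups $\Gamma_j$, put $\bar d_r=\limsup_jd_r^{\Gamma_j}$. It also satisfies (5) and (6). For $1<\rho\le2$, define
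$$\mathfrak l_\rho=\{V\in\mathfrak g:\ \bar d_r(tV)=o(t)\text{ as }t\downarrow0,\text{ for every }r\in[1,\rho)\}.$$
For $V\in\mathfrak l_\rho$, apply (5) to $\lfloor|s|/t\rfloor$ copies of $\pm tV$ and let $t\to0$. This gives
$$\bar d_r(sV)\le C(\rho-r)^{-1}s^2\|V\|_2^2\qquad(s\in\mathbf R,\ 1\le r<\rho). \tag{10}$$
By (5), (6) and (10), $\mathfrak l_\rho$ is a Lie subalgebra. The same argument with $t=t_j$ shows that
$$t_j>0,\quad t_j\to0,\quad d_\rho^{\Gamma_j}(t_jV)=o(t_j)\quad\Longrightarrow\quad V\in\mathfrak l_\rho . \tag{11}$$

Under the hypotheses of the theorem, $\gamma_j^{-1}g_j\gamma_j=\mathrm{id}+t_jR^*W+o(t_j)$ on $T_2$. By (11), $\mathfrak l_2$ contains $R^*W$ for a dense set of rotations $R$. These fields span the finite-dimensional representation generated by $W$. Hypothesis 3 and Lemma 2 therefore give $\mathfrak l_2=\mathfrak g$.

Fix a small $\varepsilon_0<\varepsilon_*$ with $\log(1/\varepsilon_0)\ge20$. By (10), we have $\bar d_{3/2}\le\frac12\varepsilon_0^{3/2}$ on the ball of radius $\varepsilon_0$ in $E$. This ball is compact and the functions $d^{\Gamma_j}_{3/2}$ are 1-Lipschitz. Hence $\Gamma_j$ satisfies $\mathcal P(3/2,\varepsilon_0)$ for all large $j$.

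Fix such a group $\Gamma$, and iterate Proposition 5 with $\varepsilon_{n+1}=\varepsilon_n^{5/4}$. The total loss of radius is $5/\log(1/\varepsilon_0)\le1/4$. So $\Gamma$ satisfies $\mathcal P(5/4,\varepsilon_n)$ for every $n$.

Now apply (11) to the *constant* sequence $\Gamma$. Its algebra $\mathfrak l_{5/4}$ contains $E$, and hence equals $\mathfrak g$. By (10), for each $V\in\mathfrak g$ there are $h_n\in\Gamma$ with $h_n=\mathrm{id}+V/n+O(n^{-2})$ on $T_{6/5}$. Convergence of Euler's method gives $h_n^{\lfloor sn\rfloor}\to\exp(sV)$ on $T_1$ for small $s>0$. This implies $C^\infty$ convergence on $S$.

The closure of $\Gamma$ thus contains the flows of $\mathfrak g$. By density of $\mathfrak g$, it contains all smooth autonomous flows in $G$. Every element of $G$ is the endpoint of a smooth isotopy in $G$, and hence a limit of products of such flows. ∎

## 3. Proof of Theorem A

Use the coordinates $p=(x,y,z)=(x_1+x_3,x_2+x_3,x_3)$. Equation (2) becomes $\Phi=0$, where
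$$\Phi=p\cdot p-1+b,\qquad b=tx_1x_2x_3+t^2P .$$
Since $|tx_1x_2x_3|\le\frac12+\frac12t^2\Pi$, we have $\Phi\ge p\cdot p-\frac32+\frac12t^2\Pi$ on $\mathbf R^3$. Dividing by $\Pi$ shows that $X$ has no real point at infinity, and so $X(\mathbf R)\subset\{p\cdot p\le3/2\}$. For small $t$, uniformly in $P\in\mathcal U$, the real locus is therefore a radial graph over $S$.

Let $s_i$ exchange the two roots of $\Phi$ in the variable $x_i$. These involutions are automorphisms of $X$, since birational self-maps of a K3 surface are regular.

**Transport to the round sphere.** Regard $b$ as a small parameter in the space of polynomials of tridegree $(2,2,2)$. Call a family of maps or functions on $S$ *regular* if, for each $r$, it is jointly holomorphic for $p\in T_r$ and $b$ near $0$.

The radial parametrization of $X(\mathbf R)$ is regular, by the implicit function theorem. The involutions $s_i$, transported to $S$, are regular too, because the coefficient of $x_i^2$ in $\Phi$ is a nonzero constant at $b=0$.

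The measure $\mu$, normalized to have mass $4\pi$, becomes $\beta_b\,dA$ with $\beta_b$ regular and $\beta_0=1$. By Lemma 3, the mean-zero solution of $\Delta\phi_b=1-\beta_b$ is regular. Following Moser [Ms], integrate the field $\nabla\phi_b/(1+s(\beta_b-1))$ for $0\le s\le1$. The resulting diffeomorphism pulls $\beta_b\,dA$ back to $dA$. It and its inverse are regular, and equal the identity at $b=0$.

After this conjugation, the $s_i$ are regular families of area-preserving diffeomorphisms of $S$. Their words of even length form a subgroup $\Gamma_b$ of the group $G$ of Case I.

**The limiting rotations.** At $b=0$, the $s_i$ are the orthogonal reflections along $(1,0,0)$, $(0,1,0)$ and $(1,1,1)$. The rotations $s_1s_3$ and $s_2s_3$ have distinct axes, and their angle $\vartheta$ satisfies $2\cos\vartheta=-2/3$. This is not an algebraic integer, so both have infinite order. They therefore generate a dense subgroup of $SO(3)$.

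**The vector field.** Modulo $O(t^2)$,
$$s_1(p)=(-x-t(y-z)z,\ y,\ z),\qquad s_2(p)=(x,\ -y-t(x-z)z,\ z).$$
Consequently
$$(s_1s_2)^2(p)=p-2tz\,(y,-x,0)+O(t^2).$$
Our changes of coordinates are $\mathrm{id}+O(t)$, so they do not affect this expansion. On $S$ its first-order term is $W=-\nabla^\perp(z^2)$, a nonzero element of $\mathcal A_2$.

Theorem 1 thus applies to every sequence of parameters $(t_j,P_j)$ with $t_j\to0$ and $P_j\in\mathcal U$. It follows that $\Gamma_b$ is dense in $G$ for all sufficiently small $t$, uniformly in $P$. Finally, $s_1$ reverses orientation, so the three involutions generate a dense subgroup of $\operatorname{Diff}^\infty_\mu(X(\mathbf R))$. ∎

## 4. Proof of Theorem B

Following Lesieutre [Le], we look for three pairs of points on a cubic surface such that any two pairs are points of tangency with a quadric. We arrange in addition that the pairs are non-real and that the cubic is close to a reducible one.

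### 4.1. The configuration

Use coordinates $(p,w)$ on $\mathbf C^4$. Let $\sigma(x,y,z)=(z,x,y)$, acting trivially on $w$. Consider the $\sigma$-invariant cubic $\Sigma=\{\Phi=0\}\subset\mathbf P^3$, where
$$\Phi=w\,(p\cdot p)+tF(p),$$
$$F=b\,xyz+c\,(x^2y+y^2z+z^2x)+(xy^2+yz^2+zx^2).$$

Let $o$ and $a$ be the images of $e_1$ and $(0,\cos\theta,\sin\theta)$ under the rotation of angle $\beta$ about $e_3$. Let $\ell\subset\mathbf P^3$ be the line spanned by $(o,0)$ and $(a,1)$. All parameters are real, with $t,\beta,\theta$ near $0$ and $b,c$ near $2$.

The line $\ell$ meets $\Sigma$ at a real point $O$ near $(o,0)$ and at two conjugate points $m_\pm$ near $(a\pm io,1)$. We normalize $m_\pm$ by $w=1$. At $t=\beta=\theta=0$,
$$m_\pm=(\pm i,1,0,1),\qquad \sigma m_\pm=(0,\pm i,1,1),\qquad \sigma^2m_\pm=(1,0,\pm i,1). \tag{12}$$
In particular, $\mathcal M=\{m_\pm,\sigma m_\pm\}$ is a basis of $\mathbf C^4$. We use the same letter for a quadratic form and its symmetric bilinear form.

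**Lemma 6.** *One can choose $b,c,\theta$, a real number $k$, and a real quadratic form $Q$ on $\mathbf C^4$, all analytic in $(t,\beta)$ near $(0,0)$, so that:*

1. *$(b,c,\theta,k)=(2,2,0,-5/2)$ at $(0,0)$, and $Q=p\cdot p$ when $t=0$;*
2. *the quadric $Q=0$ is tangent to $\Sigma$ at the four points of $\mathcal M$;*
3. *$Q(\sigma m,\sigma n)=e^{tk}Q(m,n)$ for all $m$ in the span of $m_\pm$ and all $n\in\mathbf C^4$.*

*Proof.* Take distinct $m,n\in\mathcal M$, and put $v=m-n\in\mathbf C^3$. Restricting $\Phi$ to the line through $m$ and $n$ gives
$$d\Phi_m(n)-d\Phi_n(m)=-tF(v).$$
At $t=0$, both $d\Phi_m(n)$ and $d\Phi_n(m)$ equal $-v\cdot v$, which is nonzero by (12). Hence
$$\psi(m,n)=\frac1t\log\frac{d\Phi_m(n)}{d\Phi_n(m)}$$
is antisymmetric and analytic in all parameters. At $t=0$ it equals $F(v)/(v\cdot v)$.

Put $\chi(m_\pm)=\frac12\psi(m_\pm,m_\mp)$ and $\chi(\sigma m_\pm)=\chi(m_\pm)-k$. We want to solve
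$$\psi(m,n)=\chi(m)-\chi(n)\qquad(m\ne n\text{ in }\mathcal M). \tag{13}$$
This holds automatically within each pair. There remain two conjugate pairs of equations, that is, four real equations for $(b,c,\theta,k)$.

Set $t=\beta=0$. Then $\chi(m_\pm)=0$, because $F(e_1)=0$. The equations become $F(v)-k\,v\cdot v=0$ for
$$v=(-\sin\theta+s,\ \cos\theta+s',\ \sin\theta-\cos\theta),\qquad s,s'\in\{i,-i\}.$$
Expand in the basis $ss',s,s',1$. Modulo $\theta^2$, the four coefficients are
$$\begin{aligned}
E_1&=2-b+\theta(b-2c), & E_2&=c-b+\theta(b-4c+2+2k),\\
E_3&=1-3c-2k+\theta(b+2c-4), & E_4&=2-c+\theta(b-c-3+2k).
\end{aligned}$$
They vanish at $(b,c,\theta,k)=(2,2,0,-5/2)$. At this point $d(E_2+E_4-E_1)=-15\,d\theta$, and $dE_1,dE_4,dE_3$ then determine $db,dc,dk$. The Jacobian is therefore invertible, and the implicit function theorem solves (13).

Define $Q$ on the basis $\mathcal M$ by $Q(m,\cdot)=\frac12e^{-t\chi(m)}d\Phi_m$. It is symmetric by (13), and real because the definition commutes with conjugation. Assertions 1 and 2 follow directly. Assertion 3 follows from $\Phi\circ\sigma=\Phi$ and $\chi(\sigma m_\pm)=\chi(m_\pm)-k$. ∎

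### 4.2. The surface and its automorphisms

Fix a small $\beta$, and then take $t>0$ sufficiently small.

Let $\omega=e^{2\pi i/3}$. The group of order 6 generated by $\sigma$ and complex conjugation acts freely on the conic $p\cdot p=0$, away from $(1:\omega:\omega^2)$ and its conjugate. The cubic $F$ does not vanish at these two points. So $F$ cuts the conic in six distinct non-real points.

It follows that $\Sigma$ has a single singularity, the node $(0:0:0:1)$. Projection from the node identifies the minimal resolution $\widetilde\Sigma$ with the blow-up of $\mathbf P^2$ at these six points.

Let $X$ be the blow-up of $\widetilde\Sigma$ at the six points $\sigma^jm_\pm$. By (12), and since $F(\pm i,1,0)\ne0$, the surface $X$ is the blow-up of $\mathbf P^2$ at twelve distinct non-real points. The map $\sigma$ lifts to $X$.

Let $Y$ be the blow-up of $\widetilde\Sigma$ at $m_\pm$ only. The planes containing $\ell$ cut out the pencil $|-K_Y|$, whose only base point is $O$. Thus $Y$ is a weak del Pezzo surface of degree one. Its *Bertini involution* $\tau$ is a real automorphism of $Y$ that acts on each smooth member of the pencil as inversion with origin $O$; see [Le, §2].

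**Lemma 7.** *The involution $\tau$ fixes $\sigma m_\pm$ and $\sigma^2m_\pm$. Hence it lifts to $X$.*

*Proof.* Let $n$ be one of these points, and let $\mathcal E_t$ be the section of $\Sigma$ by the plane through $\ell$ and $n$. We first show that $\mathcal E_t$ is smooth for small $t\neq0$.

By (12), the plane misses the node. So $\mathcal E_0$ is the union of a line and a smooth conic, and its singular points lie on $\{w=p\cdot p=0\}$. For $\beta=0$ these points are, up to conjugation:

* $p=(x,1+i,-1)$ with $x^2=-1-2i$, when $n=\sigma m_\pm$; here $F(p)=4-7i$;
* $p=(0,1,i)$, when $n=\sigma^2m_\pm$; here $F(p)=-1+2i$.

Thus $F\neq0$ at the singular points of $\mathcal E_0$ for all small $\beta$. The differential of $w\,(p\cdot p)$ vanishes at these points. So the $t$-derivative of the equation of $\mathcal E_t$ equals $F$ there, even though the plane moves with $t$. The total space of the family is therefore smooth along $\mathcal E_0$, and $\mathcal E_t$ is smooth for small $t\ne0$.

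One of the forms $Q$ and $Q\circ\sigma$ defines a quadric tangent to $\Sigma$ at $m_+$, $m_-$ and $n$. This form does not vanish at $O$, so its divisor on $\mathcal E_t$ is $2m_++2m_-+2n$. Since $m_++m_-+O$ is a line section, we get $2n\sim2O$. Hence $\tau(n)=n$. ∎

### 4.3. The involution near the real locus

Let $\pi$ be the orthogonal projection onto $o^\perp$, and let $R$ be the half-turn about $o$. Use the coordinates $\xi=o\cdot p$, $\mathbf y=\pi p-wa$ and $w$, in which $\ell=\{\mathbf y=0\}$.

The restriction $Q|_\ell$ has the simple zeros $m_\pm$, so $\Phi|_\ell=\Lambda_0\,Q|_\ell$ for a linear form $\Lambda_0(\xi,w)$. By tangency at $m_\pm$, the terms of $\Phi-\Lambda_0Q$ that are linear in $\mathbf y$ are also divisible by $Q|_\ell$. Therefore
$$\Phi=\Lambda Q+\Phi_2,$$
where $\Lambda$ is linear and $\Phi_2$ vanishes to order two along $\ell$. Both are analytic in $(t,\beta)$. At $t=0$ we have $\Lambda=w$ and $\Phi_2=0$.

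Consider the surface $\widehat\Sigma=\{\Phi=0,\ Q=1\}\subset\mathbf C^4$, which is generically a double cover of $\Sigma$. Its equations can be written
$$\Lambda+\Phi_2=0,\qquad Q=1 .$$
For fixed $\mathbf y$, the first equation is affine in $(\xi,w)$. Eliminating $w$ leaves a quadratic equation in $\xi$, which is $\xi^2+\mathbf y\cdot\mathbf y=1$ at $t=0$. Let $\iota$ exchange its roots.

The map $-\iota$ lifts $\tau$. Indeed, let $y_1$ be a coordinate of $\mathbf y$. On a general plane section through $\ell$, the function $y_1^2/Q$ has degree two and a double zero at $O$, so its deck involution is $\tau$. The nontrivial involution of $\Sigma$ induced by $\iota$ preserves both the plane and this function.

We parametrize $\widehat\Sigma$ near its real locus by
$$p\longmapsto\frac{(p,-tF(p))}{\sqrt{\widetilde Q(p)}}\qquad(p\cdot p=1),$$
where
$$\widetilde Q(p)=Q\big((p,-tF(p))\big)=1+tq(p)+O(t^2).$$
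Here $q$ is the quadratic form $\partial_tQ|_{t=0}$ restricted to $w=0$.

In this parametrization, $-\iota$ becomes an element $\tau_t$ of the group $G$ of Case II, and it induces $\tau$ on $X(\mathbf R)=\mathbf P^2(\mathbf R)$. The formula for the sum of the roots shows that, for each $r$, it is holomorphic in $p\in T_r$ and small $(t,\beta)$. Moreover $\tau_0=R$. Write
$$\tau_t=R\circ(\mathrm{id}+tV+O(t^2)).$$
From now on, $F$, $a$ and $k$ denote their values at $t=0$.

We have $\mathbf y\circ\tau_t=-\mathbf y$, and $\mathbf y=\pi p+t(Fa-\frac12q\,\pi p)+O(t^2)$. Comparing first-order terms gives
$$\pi V=(F+F\circ R)\,a+\tfrac12(q\circ R-q)\,\pi p. \tag{14}$$
Both coefficients are divisible by $o\cdot p$. Since $V\cdot p=0$, the field $V$ is polynomial. So $V\in\mathfrak g$, and $V$ depends continuously on $\beta$.

The residue form $dp\,dw/(d\Phi\wedge dQ)$ changes sign under $\iota$, because the derivative of a quadratic polynomial takes opposite values at its two roots. In our parametrization this form is $\pm\frac12\widetilde Q^{-1/2}\,dA$. Hence $\tau_t$ preserves the measure $\widetilde Q^{-1/2}\,dA$, which gives
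$$\operatorname{div}V=\tfrac12(q\circ R-q)\in\mathcal H_2. \tag{15}$$

### 4.4. Applying the criterion

Put
$$M=R\sigma,\qquad \gamma=o\cdot\sigma o=\cos\beta\sin\beta,\qquad \nu=o-\sigma o+\sigma^2o .$$
Then $\nu+\sigma\nu=2o$ and $\nu\cdot o=1$. So $R\nu=\sigma\nu$, and $\nu$ spans the axis of $M$. Also $\operatorname{tr}M=2\gamma$. Below, harmonics are evaluated as homogeneous harmonic polynomials.

**The divergence at $\sigma\nu$.** Put $D=q\circ\sigma-q$ and $D_{ij}=D(\sigma^io,\sigma^jo)$. Differentiating assertion 3 of Lemma 6 with $m=(o,0)$ gives $D(o,v)=k\,o\cdot v$. Thus $D_{01}=D_{02}=k\gamma$.

Since $D+D\circ\sigma+D\circ\sigma^2=0$, we also have
$$D_{00}+D_{11}+D_{22}=0,\qquad D_{01}+D_{12}+D_{02}=0 .$$
It follows that $D(\nu,\nu)=4k\gamma$. By (15),
$$(\operatorname{div}V)(\sigma\nu)=-2k\gamma\ne0\qquad\text{for small }\beta\ne0. \tag{16}$$

**The curl at $\sigma\nu$.** At $\beta=0$ we have $F+F\circ R=2xP$, where $P=y^2+2yz+2z^2$. We also have $q-q\circ R=2x\lambda$ for some linear form $\lambda(y,z)$. Then (14) gives
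$$V=2P\,(-y,x,0)+\lambda\nabla x .$$
The curl of this field is $8zP$ plus a linear function. Its component of degree three is therefore
$$(\operatorname{curl}V)_3=8\Big(zP-\tfrac15(2y+7z)\,p\cdot p\Big).$$
At $\sigma\nu=(1,1,-1)$ this equals $16$. By continuity,
$$(\operatorname{curl}V)_3(\sigma\nu)\ne0\qquad\text{for small }\beta. \tag{17}$$

**Conclusion.** Since $\operatorname{tr}M=\sin2\beta$, we can fix a small $\beta\ne0$ for which $M$ has finite order $N>5$. The rotations $M$ and $\sigma$ have distinct axes, and their orders are $N$ and $3$. By the classification of closed subgroups of $SO(3)$, they generate a dense subgroup. So the groups $\Gamma_t=\langle\tau_t,\sigma\rangle$ satisfy hypothesis 1 of Theorem 1 as $t\to0$.

Hypothesis 2 holds because
$$(\tau_t\sigma)^N=\mathrm{id}+tW+O(t^2),\qquad W=\sum_{j=0}^{N-1}(\sigma M^j)^*V .$$
Since $M\nu=\nu$, the values of $\operatorname{div}W$ and $(\operatorname{curl}W)_3$ at $\nu$ are $N$ times those in (16) and (17). Hence $W$ has nonzero components in $\mathcal B_2$ and $\mathcal A_3$, which is hypothesis 3.

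By Theorem 1, $\Gamma_t$ is dense in $G$ for all sufficiently small $t>0$. By Lemma 7, it is induced by automorphisms of $X$. ∎

## 5. Proof of Corollary C

Let $\Gamma=\operatorname{Aut}(X_{\mathbf R})$, and let $\mathcal G$ be the diffeomorphism group in which it is dense.

The surface $X$ has no nonzero holomorphic vector field. So $\Gamma$ acts on the Néron–Severi lattice with finite kernel [Li]. By the Hodge index theorem, its image is a discrete group of Lorentz transformations. The stabilizer in $\Gamma$ of an isotropic line is therefore virtually solvable. By the Gromov–Yomdin theorem, $h_{\mathbf C}(f)$ is the logarithm of the spectral radius of $f_*$.

**(1)** Let $\varphi\in\mathcal G$, and choose distinct $g_n\in\Gamma$ converging to $\varphi$. Then $\|g_{n*}\|\to\infty$. Along a subsequence, $g_{n*}/\|g_{n*}\|$ converges to a rank-one map $v\mapsto(v\cdot\xi^-)\,\xi^+$, where $\xi^\pm$ are nonzero isotropic classes.

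For every neighbourhood $U$ of the identity in $\mathcal G$, the closure of the group generated by $\Gamma\cap U$ is an open subgroup. It therefore contains a copy of $SO(3)$, and is not virtually solvable. So $\Gamma\cap U$ does not stabilize the line $\mathbf R\xi^+$. We can thus choose $s\in\Gamma\cap U$, possibly the identity, with $s_*\xi^+\notin\mathbf R\xi^-$. Then
$$\frac{\operatorname{tr}(sg_n)_*}{\|g_{n*}\|}\longrightarrow s_*\xi^+\cdot\xi^-\ne0 .$$
Hence $h_{\mathbf C}(sg_n)\to\infty$, while $sg_n\to s\varphi$. Shrinking $U$ proves (1).

**(2)** Topological entropy is continuous on the $C^\infty$ diffeomorphisms of a compact surface [Ka, Ne]. The identity component of $\mathcal G$ contains maps with horseshoes, together with their powers. By connectedness, entropy takes every value $h\ge0$ on it. Apply part (1) to a diffeomorphism of entropy $h$, and then use inequality (1).

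**(3)** The first assertion follows from part (1) and the definition of structural stability. For the second, take the projective map $\operatorname{diag}(1,2,3)$. It is Morse–Smale with three fixed points, and hence structurally stable [PS]. ∎

## References

[Ca] J. Cao, *Dynamics on projective K3 surfaces: Herman rings*, arXiv:2609.38013.

[DN] C. Dawson and M. Nielsen, *The Solovay–Kitaev algorithm*, Quantum Inf. Comput. 6 (2006).

[DT] D. DeTurck, *Rotations, shears, and two-generation on spheres*, arXiv:2610.27507.

[EE] C. Earle and J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).

[FT] S. Filip and V. Tosatti, *Gaps in the support of canonical currents on projective K3 surfaces*, arXiv:2302.08633.

[Gh] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980). See also A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Corollary S.5.13.

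[KM] J. Kollár and F. Mangolte, *Cremona transformations and diffeomorphisms of surfaces*, Adv. Math. 222 (2009).

[Le] J. Lesieutre, *Tri-Coble surfaces and their automorphisms*, arXiv:2003.01799.

[Li] D. Lieberman, *Compactness of the Chow scheme: applications to automorphisms and deformations of Kähler manifolds*, Lecture Notes in Math. 670 (1978).

[LR] F. Loray and J. Rebelo, *Minimal, rigid foliations by curves on $\mathbf{CP}^n$*, J. Eur. Math. Soc. 5 (2003).

[Mo] A. Moncet, *Real versus complex volumes on real algebraic surfaces*, arXiv:1106.2074.

[Ms] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[Ne] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[PS] J. Palis and S. Smale, *Structural stability theorems*, Proc. Sympos. Pure Math. 14 (1970).
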